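\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cont}{\mathrm{cont}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cdim}{Confdim}

\begin{document}

\title[A density problem for $\ell^p$-cohomology]
{A density problem for the $\ell^p$-cohomology of hyperbolic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a Gromov hyperbolic graph of bounded degree, every function with $p$-summable
gradient, $1\le p<\infty$, is shown to be a limit in energy of functions that
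extend continuously to the boundary at infinity. Hence the continuous first
$\ell^p$-cohomology of a hyperbolic group is dense in the full one, also below
the conformal dimension. We deduce that continuous functions are dense in the
Besov space $B^\theta_{p,p}$ of every compact Ahlfors $Q$-regular space if and
only if $\theta<1$ or $\theta p\ge Q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be an infinite connected graph of bounded degree, identified with its
set of vertices, and fix $o\in X$. For $u\colon X\to\R$ and an edge
$e=\{x,y\}$ write $|du(e)|=|u(x)-u(y)|$. Given $1\le p<\infty$, the
$p$-Dirichlet space of $X$ is
$$D^p(X)=\Big\{u\colon X\to\R \ \Big|\ \|du\|_p^p=\sum_e|du(e)|^p<\infty\Big\},$$
with the norm $|u(o)|+\|du\|_p$. The first $\ell^p$-cohomology of $X$ is the
quotient
$$\ell^pH^1(X)=D^p(X)/(\ell^p(X)+\R).$$
When $X$ is Gromov hyperbolic, let $D^p_\cont(X)$ consist of those
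$u\in D^p(X)$ that extend continuously to the Gromov compactification
$X\cup\partial X$. Its image in $\ell^pH^1(X)$ is the \emph{continuous}
cohomology $\ell^pH^1_\cont(X)$. For a hyperbolic group $G$ these spaces are
defined through a Cayley graph.

The use of $\ell^p$-cohomology as a quasi-isometry invariant in negative
curvature goes back to P.~Pansu \cite{P} and M.~Gromov \cite{G}. M.~Bourdon and
H.~Pajot \cite{BP} expressed it as a function space on the boundary. Let
$(Z,d,\mu)$ be a compact Ahlfors $Q$-regular space, and let $\theta>0$. The
Besov space $B^\theta_{p,p}(Z)$ consists of all $f\in L^p(Z)$ with
$$[f]_{\theta,p}^p=\int_Z\int_Z
\frac{|f(\xi)-f(\eta)|^p}{d(\xi,\eta)^{Q+\theta p}}\,d\mu(\xi)\,d\mu(\eta)<\infty,$$
and it is normed by $\|f\|_{L^p}+[f]_{\theta,p}$. The boundary of a
non-elementary hyperbolic group $G$ is Ahlfors $Q$-regular in a visual metric,
for some $Q>0$ \cite{Co}, and by \cite{BP}
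\begin{equation}\label{eq:BP}
\ell^pH^1(G)\cong B^{Q/p}_{p,p}(\partial G)/\R .
\end{equation}

If $\theta<1$, then Lipschitz functions are dense in $B^\theta_{p,p}(Z)$; see
e.g.\ \cite{BBS}. In \eqref{eq:BP} one may use any Ahlfors regular metric
quasisymmetric to a visual one, and the infimum of the dimensions of these
metrics is the conformal dimension $\Cdim(\partial G)$. Thus for
$p>\Cdim(\partial G)$ the space $\ell^pH^1(G)$ is nonzero and the continuous
classes are dense in it.

For smaller $p$ the cohomology can still be nonzero, as Bourdon \cite{B} showed
by means of amalgamated products. This range was studied by Bourdon and
B.~Kleiner \cite{BK15}. They work with $\ell^pH^1_\cont$, from which they obtain
an equivalence relation on the boundary and associated critical exponents. They
prove that, for a connected boundary, continuous classes separate the points of
$\partial G$ exactly when $p>\Cdim(\partial G)$. So for
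$p\le\Cdim(\partial G)$ there are no arbitrarily fine partitions of unity of
finite energy, and the usual smoothing procedures are not available.

The difficulty is a real one. T.~Kumagai, N.~Shanmugalingam and R.~Shimizu
\cite{KSS} considered two $n$-cubes joined at a vertex. For $1<p<n$ the space
$B^1_{p,p}$ of this set is two-dimensional, while its only continuous elements
are the constants.

This leaves the question of whether anything is lost by restricting attention to
continuous classes. To our knowledge it was not even known whether
$\ell^pH^1(G)$ can be nonzero while $\ell^pH^1_\cont(G)$ vanishes. Our main
result answers the question for all $p$, and it requires no group action and no
hypothesis on the boundary.

\begin{thm}\label{thm:main}
Let $X$ be a Gromov hyperbolic graph of bounded degree and let $1\le p<\infty$.
Then $D^p_\cont(X)$ is dense in $D^p(X)$. More precisely, for every
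$u\in D^p(X)$ and every finite set $F\subset X$ there is $v\in D^p_\cont(X)$
such that
$$v=u\ \text{ on } F\qquad\text{and}\qquad
|dv(e)|\le|du(e)|\ \text{ for every edge } e.$$
\end{thm}

\begin{cor}\label{cor:group}
Let $G$ be a non-elementary hyperbolic group and let $1\le p<\infty$. Then
$\ell^pH^1_\cont(G)$ is dense in the Banach space $\ell^pH^1(G)$. In particular,
the two spaces vanish for the same values of $p$.
\end{cor}

For Besov spaces, Theorem~\ref{thm:main} settles the conformally invariant case
$\theta p=Q$. This is the missing case in the following classification.

\begin{thm}\label{thm:besov}
Let $Q>0$, $\theta>0$ and $1\le p<\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every compact Ahlfors $Q$-regular space $Z$, the set
$C(Z)\cap B^\theta_{p,p}(Z)$ is dense in $B^\theta_{p,p}(Z)$.
\item[(ii)] Either $\theta<1$ or $\theta p\ge Q$.
\end{enumerate}
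\end{thm}

Vanishing theorems for continuous classes now become vanishing theorems for all
classes. Bourdon and Pajot \cite{BP} determined the exponents with
$\ell^pH^1(G)\ne0$ when $\partial G$ is quasisymmetric to a Loewner space. Under
the weaker combinatorial Loewner property of \cite{BK13}, the corresponding
result was obtained in \cite{BK15} for continuous classes. We extend it to the
full cohomology.

\begin{cor}\label{cor:clp}
Let $G$ be a hyperbolic group whose boundary has the combinatorial Loewner
property, and let $1\le p<\infty$. Then $\ell^pH^1(G)\neq0$ if and only if
$p>\Cdim(\partial G)$.
\end{cor}

We keep the given function on a large core and rebuild it outside, at a cost
controlled by the energy of the tail. This scheme was used for Sobolev spaces on
domains by P.~Koskela and Y.~R.-Y.~Zhang \cite{KZ} and by Koskela, T.~Rajala and
Zhang \cite{KRZ}, who rebuild the function with a partition of unity. Here we use
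a discrete form of Lebesgue's straightening \cite{Le}, which produces a monotone
function. In $\R^n$, the continuity of monotone functions of finite $n$-energy is
classical; see \cite{M}. Its proof relies on a Sobolev inequality on spheres. Our
substitute is that every path running from a shadow back to the core can be
reached along a binary tree, and this works for all $p$ at once. Binary branching
along curves was used by J.~Lindquist \cite{Li} to bound capacities from below in
hyperbolic fillings.

In Section~\ref{sec:prelim} we collect what is needed about hyperbolic graphs and
fillings. Section~\ref{sec:core} is devoted to the straightening and to the
oscillation estimate for monotone functions. The results stated above are proved
in Section~\ref{sec:proofs}.

We write $A\lesssim B$ if $A\le CB$ with a constant $C$ that depends only on the
fixed data, and $A\sim B$ if the reverse estimate holds as well. The graph
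distance is $|x-y|$, and $|x|=|x-o|$. Paths are finite, and a single vertex counts
as a path. Components of a set of vertices are those of the induced subgraph.
Balls $B(\xi,r)$ in a metric space are open. Ahlfors $Q$-regularity means that
$\diam Z>0$ and that $\mu(B(\xi,r))\sim r^Q$ for $\xi\in Z$ and $0<r\le\diam Z$.
Finally, $\osc_Af=\sup_Af-\inf_Af$.

\section{Preliminaries}\label{sec:prelim}

The Gromov product of two vertices is
$$(x|y)=\tfrac12\big(|x|+|y|-|x-y|\big).$$
We have $(x|x)=|x|$ and $0\le(x|y)\le\min\{|x|,|y|\}$. Replacing $y$ by a
neighbor changes $(x|y)$ by at most $1$. The graph $X$ is Gromov hyperbolic if
there is $\delta$ such that
\begin{equation}\label{eq:hyp}
(x|z)\ge\min\{(x|y),(y|z)\}-\delta\qquad\text{for all }x,y,z\in X.
\end{equation}
From now on $X$ satisfies \eqref{eq:hyp} with an integer $\delta\ge1$, and its
degrees are at most $\Delta$.

Fix a geodesic from $o$ to each vertex $a$. For an integer $0\le n\le|a|$, let
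$a[n]$ be the vertex of this geodesic with $|a[n]|=n$. Note that $(a|a[n])=n$.

\begin{lem}\label{lem:geod}
Let $n\ge0$ be an integer and let $|a|,|b|\ge n$.
\begin{enumerate}
\item[(i)] If $(a|b)\ge n$, then $|a[n]-b[n]|\le4\delta$.
\item[(ii)] If $a[n]=b[n]$, then $(a|b)\ge n$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), two applications of \eqref{eq:hyp} along the chain $a[n],a,b,b[n]$ give
$(a[n]\,|\,b[n])\ge n-2\delta$, which is the claim. In (ii) we have
$|a-b|\le(|a|-n)+(|b|-n)$.
\end{proof}

\begin{defn}
For an integer $R\ge0$, the $R$-shadow of a vertex $x$ is
$$S_R(x)=\{y\in X\mid (x|y)\ge|x|-R\}.$$
For $v\colon X\to\R$ we set
$$\omega_Rv(x)=\sup_{y\in S_R(x)}|v(y)-v(x)|,\qquad
g_Rv(x)=\max_{|y-x|\le R}|v(y)-v(x)|.$$
\end{defn}

The number $g_Rv(x)$ is at most the sum of $|dv|$ over the edges within distance
$R$ of $x$. Since the degrees are bounded,
\begin{equation}\label{eq:g}
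\|g_Rv\|_{\ell^p}\le C(\Delta,R)\,\|dv\|_p .
\end{equation}
For general $v$ there is no such estimate for $\omega_Rv$, which may be infinite.

\begin{lem}\label{lem:count}
Given $z\in X$ and $m\ge0$, there are at most $C(\delta,\Delta,R)$ vertices $x$
with $|x|=m$ and $z\in S_R(x)$.
\end{lem}

\begin{proof}
Two such vertices $x,x'$ satisfy $(x|x')\ge m-R-\delta$, and therefore
$|x-x'|\le2R+2\delta$.
\end{proof}

\begin{lem}\label{lem:extend}
If $\omega_\delta v(x)\to0$ as $|x|\to\infty$, then $v$ extends continuously to
$X\cup\partial X$.
\end{lem}

\begin{proof}
Let $\lambda_n=\max_{|x|=n}\omega_\delta v(x)$. If $(y|y')\ge n$, then both $y$
and $y'$ lie in $S_\delta(y[n])$ by \eqref{eq:hyp}. Hence
\begin{equation}\label{eq:unif}
(y|y')\ge n\quad\Longrightarrow\quad|v(y)-v(y')|\le2\lambda_n .
\end{equation}
Each $\xi\in\partial X$ has, for every $n$, a neighborhood in $X\cup\partial X$
in which any two vertices have Gromov product at least $n$. Since
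$\lambda_n\to0$, it follows from \eqref{eq:unif} that $v$ has a limit at $\xi$,
and that the resulting extension is continuous.
\end{proof}

Next we recall the hyperbolic filling of a compact Ahlfors $Q$-regular space
$(Z,d,\mu)$. The two lemmas below are known \cite{BP,BS,BBS}. We include their
short proofs because we need the full range $\theta>0$.

Rescale the metric so that $\diam Z=1/2$. For each $n\ge0$ choose a maximal subset
of $Z$ whose points are at mutual distance at least $2^{-n}$, and index it as
$\{\xi_x\mid x\in V_n\}$ with pairwise disjoint index sets $V_n$. Then
$V_0=\{o\}$ is a single point. For $x\in V_n$ put $B_x=B(\xi_x,2^{1-n})$. The
filling $X_Z$ has vertex set $\bigcup_nV_n$, and distinct vertices $x\in V_n$ and
$y\in V_m$ are adjacent if $|n-m|\le1$ and $B_x\cap B_y\ne\emptyset$. By Ahlfors
regularity the degrees are bounded, and for each $n$ the balls $B_x$, $x\in V_n$,
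have uniformly bounded overlap.

Choose Borel maps $x_n\colon Z\to V_n$ with $d(\xi,\xi_{x_n(\xi)})<2^{-n}$. The
vertices $x_n(\xi)$ and $x_{n+1}(\xi)$ are adjacent, and $x_n(\xi_x)=x$ for
$x\in V_n$. Thus $|x|=n$ on $V_n$. Moreover,
\begin{equation}\label{eq:adj}
d(\xi,\eta)\le2^{-n}\quad\Longrightarrow\quad|x_n(\xi)-x_n(\eta)|\le1,
\end{equation}
because both of the corresponding balls contain $\eta$.

\begin{lem}\label{lem:filling}
For $x,y\in X_Z$ we have
$$2^{-(x|y)}\sim\rho(x,y):=d(\xi_x,\xi_y)+2^{-|x|}+2^{-|y|}.$$
In particular, $X_Z$ is Gromov hyperbolic.
\end{lem}

\begin{proof}
Suppose that $\rho(x,y)\le2^{-m}$ for an integer $m\ge0$. Join $x$ to
$x_m(\xi_x)$ and $y$ to $x_m(\xi_y)$, and use \eqref{eq:adj}. This gives
$|x-y|\le|x|+|y|-2m+1$. Hence $2^{-(x|y)}\lesssim\rho(x,y)$, an estimate that is
trivial when $\rho(x,y)>1$.

Conversely, let $x=w_0,\dots,w_N=y$ be a geodesic. With $j_0=(|x|-|y|+N)/2$,
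$$|w_j|\ge\max\{|x|-j,\ |y|-N+j\}=(x|y)+|j-j_0| .$$
Thus $\rho(x,y)\lesssim\sum_j2^{-|w_j|}\lesssim2^{-(x|y)}$. Finally,
\eqref{eq:hyp} follows from $\rho(x,z)\le2\max\{\rho(x,y),\rho(y,z)\}$.
\end{proof}

For $u\colon X_Z\to\R$, let $\alpha_n(u)$ be the $\ell^p$-norm of $|du|$ on the
edges $\{x,y\}$ with $\min\{|x|,|y|\}=n$. For $f\in L^1(Z)$ and such $u$, put
$$Pf(x)=\frac1{\mu(B_x)}\int_{B_x}f\,d\mu,\qquad
Tu(\xi)=\lim_{n\to\infty}u(x_n(\xi)),$$
the latter wherever the limit exists. By the Lebesgue differentiation theorem,
$TPf=f$ almost everywhere.

\begin{lem}\label{lem:trace}
Let $1\le p<\infty$.
\begin{enumerate}
\item[(i)] If $\theta>0$ and $f\in B^\theta_{p,p}(Z)$, then
$\sum_n2^{n(\theta p-Q)}\alpha_n(Pf)^p\lesssim[f]_{\theta,p}^p$.
\item[(ii)] If $u\in D^p(X_Z)$, then $Tu$ exists almost everywhere and
$\|Tu-u(o)\|_{L^p}+[Tu]_{Q/p,p}\lesssim\|du\|_p$.
\end{enumerate}
\end{lem}

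\begin{proof}
By Jensen's inequality and bounded overlap,
$$\alpha_n(Pf)^p\lesssim2^{2nQ}\iint_{\{d(\xi,\eta)\le2^{3-n}\}}
|f(\xi)-f(\eta)|^p\,d\mu\,d\mu .$$
Multiplying by $2^{n(\theta p-Q)}$ and summing a geometric series under the
integral gives (i).

For (ii), write $U_n=u\circ x_n$ and $\alpha_n=\alpha_n(u)$. Then
$\|U_{n+1}-U_n\|_{L^p}\lesssim2^{-nQ/p}\alpha_n$. Hence $U_n$ converges almost
everywhere and in $L^p$, and
$$\|Tu-U_n\|_{L^p}\lesssim\sum_{k\ge n}2^{-kQ/p}\alpha_k .$$
The case $n=0$ bounds $\|Tu-u(o)\|_{L^p}$. Let $W_n$ be the set of pairs
$(\xi,\eta)$ with $2^{-n-1}<d(\xi,\eta)\le2^{-n}$. Comparing $Tu$ with $U_n$ and
using \eqref{eq:adj}, we get
$$\Big(\iint_{W_n}\frac{|Tu(\xi)-Tu(\eta)|^p}{d(\xi,\eta)^{2Q}}\,d\mu\,d\mu\Big)^{1/p}
\lesssim\alpha_n+2^{nQ/p}\|Tu-U_n\|_{L^p}
\lesssim\sum_{k\ge n}2^{(n-k)Q/p}\alpha_k .$$
Take $\ell^p$-norms in $n$ and apply Young's inequality.
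\end{proof}

\section{Straightening and branching}\label{sec:core}

\subsection{Straightening outside the core}
This subsection uses only that $X$ is connected.

\begin{defn}\label{def:monotone}
Let $F\subset X$ be finite and nonempty. A function $v\colon X\to\R$ is monotone
outside $F$ if, for every $t\in\R$, each component of $\{v>t\}$ and each component
of $\{v<t\}$ meets $F$.
\end{defn}

The condition applies to infinite components as well as to finite ones. In
particular, such a function takes its values between $\min_Fv$ and $\max_Fv$.

\begin{lem}\label{lem:straight}
For every $u\colon X\to\R$ and every finite nonempty $F\subset X$ there is a
function $v$, monotone outside $F$, such that $v=u$ on $F$ and $|dv|\le|du|$ on
every edge.
\end{lem}

\begin{proof}
We first lower the peaks of $u$. Set
$$w(y)=\sup_\gamma\,\min_\gamma u,$$
where $\gamma$ runs over the paths from $y$ to $F$. Then $-\infty<w\le u$, and
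$w=u$ on $F$. If $y$ and $y'$ are adjacent, then by prolonging paths we obtain
$$w(y)\ge\min\{u(y),w(y')\}.$$
If $w(y')>w(y)$, this forces $w(y)=u(y)$, and so $0<w(y')-w(y)\le u(y')-u(y)$.
Therefore $|dw|\le|du|$. If $w(y)>t$, there is a path from $y$ to $F$ on which
$u>t$. Its final segments show that $w>t$ along it. Thus every component of
$\{w>t\}$ meets $F$.

Next we fill the valleys of $w$ by setting
$$v(y)=\inf_\gamma\,\max_\gamma w .$$
The preceding paragraph, applied to $-w$, shows that $v\ge w$, that $v=w=u$ on
$F$, that $|dv|\le|dw|$, and that every component of $\{v<t\}$ meets $F$. It also
gives
\begin{equation}\label{eq:step}
v(y)\le\max\{w(y),v(y')\}\qquad\text{for adjacent }y,y'.
\end{equation}

It remains to treat a component $A$ of $\{v>t\}$. Suppose that $A\cap F=\emptyset$.
Since $v\ge w$, a component of $\{w>t\}$ that meets $A$ is contained in $A$. Every
such component meets $F$, so $w\le t$ on $A$. As $X$ is connected, some $y\in A$
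has a neighbor $y'\notin A$, and then $v(y')\le t$. Now \eqref{eq:step} gives
$v(y)\le t$, a contradiction.
\end{proof}

\subsection{A binary tree attached to a path}
Consider a path that starts at $y$ and returns to the ball of radius $n$ about $o$.
It may stay far from the vertex $y[n]$. The next lemma shows that it can
nevertheless be reached from $y[n]$ along routes that spread out at a uniform
exponential rate.

\begin{lem}\label{lem:tree}
Let $n\ge0$ be an integer and put $n_k=n+3\delta k$. Let $\gamma$ be a path from a
vertex $y$ with $|y|\ge n$ to a vertex $b$ with $|b|\le n$. Then there are sets
$E_k\subset X$, $k\ge0$, with the following properties.
\begin{enumerate}
\item[(i)] The set $E_k$ has at most $2^k$ elements, and every $z\in E_k$
satisfies $|z|=n_k$ and $(y|z)\ge n-2\delta$.
\item[(ii)] For every $v\colon X\to\R$,
$$\min_{a\in\gamma}|v(a)-v(y[n])|\le
\sum_{k\ge0}2^{-k}\sum_{z\in E_k}g_{7\delta}v(z).$$
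\end{enumerate}
\end{lem}

\begin{proof}
\emph{Construction.} We assign vertices $a_\sigma\in\gamma$ to certain finite
binary words $\sigma$, beginning with $a_\emptyset=y$. A word $\sigma$ of length
$k$ for which $a_\sigma$ has been defined is called \emph{active} if
$|a_\sigma|\ge n_k$, and \emph{terminal} otherwise. The empty word is active.
Terminal words are not continued.

Let $\sigma$ be active and of length $k$. As $a$ moves along $\gamma$ from
$a_\sigma$ to $b$, the number $(a_\sigma|a)$ starts at $|a_\sigma|\ge n_k$, ends at
a value at most $|b|\le n_k$, and changes by at most $1$ in each step. Let
$a_{\sigma1}$ be the last vertex at which it is at least $n_k$, and let
$a_{\sigma0}=a_\sigma$. Then
\begin{equation}\label{eq:children}
(a_\sigma|a_{\sigma i})\ge n_k\quad\text{for }i=0,1,\qquad\text{and}\qquad
(a_{\sigma0}|a_{\sigma1})<n_k+1 .
\end{equation}
Since $\gamma$ is finite, the lengths of active words are bounded.

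Put $z_\sigma=a_\sigma[n_k]$ if $\sigma$ is active and of length $k$, and
$z_\sigma=a_\sigma$ if $\sigma$ is terminal. Let $E_k$ be the set of all $z_\sigma$
with $\sigma$ active and of length $k$.

\emph{Location.} Let $\sigma$ be active and of length $k$, and let
$c_0=y,c_1,\dots,c_k=a_\sigma$ be the vertices assigned to its prefixes. We claim
that $(c_j|c_k)\ge n_j-\delta$ for $0\le j\le k$. This holds for $j=k$. If it holds
for $j+1$, then by \eqref{eq:hyp} and \eqref{eq:children}
$$(c_j|c_k)\ge\min\{n_j,\ n_{j+1}-\delta\}-\delta=n_j-\delta .$$
Thus $(y|a_\sigma)\ge n-\delta$. Since $(a_\sigma|z_\sigma)=n_k$, we get
$(y|z_\sigma)\ge n-2\delta$. This proves (i).

\emph{Separation.} We show by induction on $k$ that distinct active words
$\sigma,\tau$ of length $k$ satisfy
\begin{equation}\label{eq:sep}
(a_\sigma|a_\tau)<n_k-2\delta .
\end{equation}
There is nothing to prove for $k=0$. Consider distinct active words $\sigma i$ and
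$\tau j$ of length $k+1$. If $\sigma=\tau$, the estimate follows from
\eqref{eq:children}, because $n_k+1\le n_{k+1}-2\delta$. If $\sigma\ne\tau$, then
the induction hypothesis, \eqref{eq:children} and two applications of
\eqref{eq:hyp} give
$$n_k-2\delta>(a_\sigma|a_\tau)\ge\min\{n_k,\ (a_{\sigma i}|a_{\tau j})\}-2\delta .$$
Hence $(a_{\sigma i}|a_{\tau j})<n_k<n_{k+1}-2\delta$, as required. By
\eqref{eq:sep} and Lemma~\ref{lem:geod}(ii), the map $\sigma\mapsto z_\sigma$ is
injective on the active words of length $k$.

\emph{Averaging.} Let $\sigma$ be active and of length $k$. By \eqref{eq:children}
we have $|a_{\sigma i}|\ge n_k$, and by Lemma~\ref{lem:geod}(i) the vertex
$a_{\sigma i}[n_k]$ is within distance $4\delta$ of $z_\sigma$. It is also within
distance $3\delta$ of $z_{\sigma i}$, whether $\sigma i$ is active or terminal.
Therefore
$$|v(z_{\sigma i})-v(z_\sigma)|\le g_{7\delta}v(z_\sigma).$$
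Toss a fair coin until the word obtained, say $\tau$, is terminal. Then
$z_\tau\in\gamma$ and $z_\emptyset=y[n]$, so that
$$\min_{a\in\gamma}|v(a)-v(y[n])|\le|v(z_\tau)-v(z_\emptyset)|
\le\sum_{\sigma\text{ proper prefix of }\tau}g_{7\delta}v(z_\sigma).$$
The proper prefixes of $\tau$ are active, and a given active word of length $k$ is
among them with probability $2^{-k}$. Taking expectations and using the injectivity
above, we obtain (ii).
\end{proof}

\subsection{Oscillation of a monotone function on shadows}
For monotone functions, the balls in \eqref{eq:g} can be replaced by shadows.

\begin{prop}\label{prop:osc}
Let $r,R\ge0$ be integers and let $1\le p<\infty$. If $v\in D^p(X)$ is monotone
outside $F=\{x\in X\mid|x|\le r\}$, then
$$\sum_{|x|\ge r+R}\omega_Rv(x)^p\le C(\delta,\Delta,R,p)\,\|dv\|_p^p .$$
In particular, $\omega_Rv\in\ell^p(X)$.
\end{prop}

\begin{proof}
Write $g=g_{R+7\delta}v$. For $x\in X$ and $k\ge0$ define
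$$A_k(x)=\{z\in S_{R+3\delta}(x)\mid|z|=|x|-R+3\delta k\},\qquad
G_k(x)=\Big(\sum_{z\in A_k(x)}g(z)^p\Big)^{1/p}.$$
We claim that
\begin{equation}\label{eq:pointwise}
\omega_Rv(x)\le M(x):=g(x)+\sum_{k\ge0}2^{-k/p}G_k(x)
\qquad\text{if }|x|\ge r+R .
\end{equation}

Fix such an $x$ and a vertex $y\in S_R(x)$, and put $n=|x|-R\ge r$. Then
$|y|\ge(x|y)\ge n$. By Lemma~\ref{lem:geod}(i) we have $|y[n]-x|\le4\delta+R$, and
so $|v(y[n])-v(x)|\le g(x)$.

Let $\gamma$ be any path from $y$ to $F$, and let $E_k$ be the sets given by
Lemma~\ref{lem:tree}. For $z\in E_k$,
$$(x|z)\ge\min\{(x|y),(y|z)\}-\delta\ge n-3\delta .$$
Hence $E_k\subset A_k(x)$. Since $E_k$ has at most $2^k$ elements, H\"older's
inequality gives
$$2^{-k}\sum_{z\in E_k}g(z)\le2^{-k/p}G_k(x).$$
By Lemma~\ref{lem:tree}(ii), every path from $y$ to $F$ therefore contains a vertex
$a$ with $|v(a)-v(x)|\le M(x)$.

Let $\epsilon>0$. By monotonicity, some path from $y$ to $F$ lies in
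$\{v>v(y)-\epsilon\}$, which yields $v(y)-\epsilon<v(x)+M(x)$. Another one lies in
$\{v<v(y)+\epsilon\}$, which yields $v(y)+\epsilon>v(x)-M(x)$. This proves
\eqref{eq:pointwise}.

For fixed $k$ and $z$, the condition $z\in A_k(x)$ determines $|x|$. By
Lemma~\ref{lem:count} it holds for at most $C(\delta,\Delta,R)$ vertices $x$.
Consequently $\|G_k\|_{\ell^p}\lesssim\|g\|_{\ell^p}$, uniformly in $k$.
Minkowski's inequality and \eqref{eq:g} now give
$\|M\|_{\ell^p}\lesssim\|dv\|_p$, and the desired estimate follows. The last
assertion holds because $v$ is bounded and only finitely many vertices satisfy
$|x|<r+R$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:besov} and of the corollaries}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u\in D^p(X)$. Every finite set is contained in $F_r=\{x\mid|x|\le r\}$ for
some integer $r$, so it suffices to consider these sets. Let $v_r$ be the function
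that Lemma~\ref{lem:straight} associates with $u$ and $F_r$. Then $v_r=u$ on $F_r$
and $|dv_r|\le|du|$. In particular, $v_r\in D^p(X)$. By
Proposition~\ref{prop:osc},
\begin{equation}\label{eq:summable}
\omega_Rv_r\in\ell^p(X)\qquad\text{for every }R .
\end{equation}
Thus $v_r\in D^p_\cont(X)$ by Lemma~\ref{lem:extend}. Finally, $v_r(o)=u(o)$ and
$$\|d(u-v_r)\|_p^p\le2^p\sum_{e\not\subset F_r}|du(e)|^p\longrightarrow0
\qquad\text{as }r\to\infty .$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
Since $G$ is non-amenable, the Sobolev inequality $\|w\|_{\ell^p}\lesssim\|dw\|_p$
holds for $w\in\ell^p(G)$. Hence $\ell^p(G)+\R$ is closed in $D^p(G)$, and
$\ell^pH^1(G)$ is a Banach space. The image of the dense subspace $D^p_\cont(G)$ is
dense in this quotient. In particular, it is zero only if the quotient is zero.
\end{proof}

On the boundary, \eqref{eq:summable} gives more than continuity.

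\begin{lem}\label{lem:critical}
Let $Z$ be a compact Ahlfors $Q$-regular space and let $1\le p<\infty$. The
continuous functions $h\in B^{Q/p}_{p,p}(Z)$ that satisfy
\begin{equation}\label{eq:oscsum}
\sum_{n\ge0}\sum_{x\in V_n}(\osc_{B_x}h)^p<\infty
\end{equation}
are dense in $B^{Q/p}_{p,p}(Z)$.
\end{lem}

\begin{proof}
Let $f\in B^{Q/p}_{p,p}(Z)$. By Lemma~\ref{lem:trace}(i), $u=Pf$ belongs to
$D^p(X_Z)$. Let $v_r$ be as in the proof of Theorem~\ref{thm:main}, and put
$h_r=Tv_r$. Since $Tu=f$ almost everywhere, Lemma~\ref{lem:trace}(ii) applied to
$u-v_r$ shows that $h_r\to f$ in $B^{Q/p}_{p,p}(Z)$.

By Lemma~\ref{lem:filling} there is an integer $R$ such that $x_m(\xi)\in S_R(x)$
whenever $\xi\in B_x$ and $m\ge|x|$. Taking $x=x_n(\xi)$ and using
\eqref{eq:summable}, we see that $(v_r(x_m(\xi)))_m$ is a Cauchy sequence. So $h_r$
is defined at every point of $Z$. For arbitrary $x$ the same inclusion gives
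$$\osc_{B_x}h_r\le2\,\omega_Rv_r(x).$$
Hence $h_r$ satisfies \eqref{eq:oscsum}. For each $n$ the balls $B_x$, $x\in V_n$,
form an open cover of $Z$, so \eqref{eq:oscsum} implies that $h_r$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:besov}]
Assume (ii). For $\theta<1$, Lipschitz functions are dense \cite{BBS}. For
$\theta p=Q$ we apply Lemma~\ref{lem:critical}. Suppose that $\theta p>Q$, and let
$f\in B^\theta_{p,p}(Z)$. By Lemma~\ref{lem:trace}(i) we have
$\alpha_n(Pf)\le C2^{-n(\theta-Q/p)}$. Hence the functions $Pf\circ x_n$ converge
uniformly, and their limit is continuous by \eqref{eq:adj}. This limit agrees with
$f$ almost everywhere. Thus (i) holds in all three cases.

Now assume that (ii) fails, that is, $1\le\theta<Q/p$. Then $Q>1$. We use the gluing
of \cite{KSS}, with cubes replaced by the spaces of T.~Laakso. By \cite{La} there is
a compact Ahlfors $Q$-regular space $Y$ that supports a $(1,1)$-Poincar\'e
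inequality. In particular, every Lipschitz function $h$ on $Y$ satisfies
\begin{equation}\label{eq:PI}
\int_Y|h-h_Y|\,d\mu\lesssim\int_Y\Lip h\,d\mu ,
\end{equation}
where $h_Y$ is the mean of $h$ and $\Lip h$ is its pointwise Lipschitz constant.

We first recall why every $f\in B^\theta_{p,p}(Y)$ is constant. For each $n$, take a
partition of unity $(\varphi_x)_{x\in V_n}$ on $Y$ by $C2^n$-Lipschitz functions,
subordinate to the balls $B_x$. The discrete convolutions
$$f_n=\sum_{x\in V_n}Pf(x)\,\varphi_x$$
converge to $f$ in $L^1(Y)$. On $B_x$ we have
$f_n-Pf(x)=\sum_y(Pf(y)-Pf(x))\varphi_y$, where $y$ runs over the neighbors of $x$
in $V_n$. Hence
$$\|\Lip f_n\|_{L^p}\lesssim2^{n(1-Q/p)}\alpha_n(Pf)
\le2^{n(\theta-Q/p)}\alpha_n(Pf),$$
which tends to zero by Lemma~\ref{lem:trace}(i). By \eqref{eq:PI}, $f$ is constant
almost everywhere.

Let $Z$ consist of two copies $Y_1,Y_2$ of $Y$ joined at one point $\zeta$, with
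$d(\xi,\eta)=d(\xi,\zeta)+d(\zeta,\eta)$ for $\xi\in Y_1$ and $\eta\in Y_2$. This
space is compact and Ahlfors $Q$-regular. A continuous element of
$B^\theta_{p,p}(Z)$ is constant on each copy, and hence on $Z$. On the other hand,
$$[\chi_{Y_1}]_{\theta,p}^p
=2\int_{Y_1}\int_{Y_2}
\frac{d\mu(\eta)\,d\mu(\xi)}{(d(\xi,\zeta)+d(\zeta,\eta))^{Q+\theta p}}
\lesssim\int_{Y_1}\frac{d\mu(\xi)}{d(\xi,\zeta)^{\theta p}}<\infty,$$
because $\theta p<Q$. The function $\chi_{Y_1}$ is not a limit of constants, so (i)
fails.
\end{proof}

For disjoint compact sets $E,F\subset Z$, the combinatorial $q$-modulus at level $n$
is
$$\Mod_q(E,F,n)=\inf\sum_{x\in V_n}\varrho(x)^q .$$
Here the infimum is over all $\varrho\colon V_n\to[0,\infty)$ such that
$\sum_{B_x\cap\gamma\ne\emptyset}\varrho(x)\ge1$ for every curve $\gamma$ in $Z$
joining $E$ to $F$. The combinatorial Loewner property of \cite{BK13} consists of
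two-sided bounds for these moduli, for some exponent $q$. We need only the
following part of its definition: $Z$ is connected, and
\begin{equation}\label{eq:clp}
\liminf_{n\to\infty}\Mod_q(E,F,n)>0
\end{equation}
for all disjoint non-degenerate continua $E,F\subset Z$. If $Z$ is the boundary of a
hyperbolic group, the exponent $q$ in the combinatorial Loewner property equals the
conformal dimension; see \cite{BK13,CP}.

\begin{proof}[Proof of Corollary~\ref{cor:clp}]
Let $Z=\partial G$ carry a visual metric, which is Ahlfors $Q$-regular, and put
$q=\Cdim(\partial G)$. For $p>q$ the cohomology is nonzero by \cite{BP}, as recalled
in the introduction.

Let $p\le q$, and suppose that $\ell^pH^1(G)\ne0$. By \eqref{eq:BP} and
Lemma~\ref{lem:critical} there is a non-constant continuous function $h$ on $Z$ that
satisfies \eqref{eq:oscsum}. After an affine change of $h$, the open sets $\{h<0\}$
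and $\{h>1\}$ are nonempty. Since $Z$ is a continuum, they contain non-degenerate
continua $E$ and $F$, respectively.

If a curve $\gamma$ joins $E$ to $F$, then $[0,1]$ is covered by the sets $h(B_x)$
with $x\in V_n$ and $B_x\cap\gamma\ne\emptyset$. Hence $\varrho(x)=\osc_{B_x}h$ is
admissible, and
$$\Mod_q(E,F,n)\le\sum_{x\in V_n}(\osc_{B_x}h)^q
\le\Big(\sum_{x\in V_n}(\osc_{B_x}h)^p\Big)^{q/p}.$$
The right-hand side tends to zero by \eqref{eq:oscsum}, which contradicts
\eqref{eq:clp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBS} A. Bj\"orn, J. Bj\"orn and N. Shanmugalingam,
\emph{Extension and trace results for doubling metric measure spaces and their
hyperbolic fillings}, J. Math. Pures Appl. \textbf{159} (2022), 196--249.

\bibitem{BS} M. Bonk and E. Saksman,
\emph{Sobolev spaces and hyperbolic fillings},
J. Reine Angew. Math. \textbf{737} (2018), 161--187.

\bibitem{B} M. Bourdon,
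\emph{Cohomologie $\ell_p$ et produits amalgam\'es},
Geom. Dedicata \textbf{107} (2004), 85--98.

\bibitem{BK13} M. Bourdon and B. Kleiner,
\emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter
groups}, Groups Geom. Dyn. \textbf{7} (2013), 39--107.

\bibitem{BK15} M. Bourdon and B. Kleiner,
\emph{Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic
spaces}, Groups Geom. Dyn. \textbf{9} (2015), 435--478.

\bibitem{BP} M. Bourdon and H. Pajot,
\emph{Cohomologie $\ell_p$ et espaces de Besov},
J. Reine Angew. Math. \textbf{558} (2003), 85--108.

\bibitem{CP} M. Carrasco Piaggio,
\emph{On the conformal gauge of a compact metric space},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), 495--548.

\bibitem{Co} M. Coornaert,
\emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens
de Gromov}, Pacific J. Math. \textbf{159} (1993), 241--270.

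\bibitem{G} M. Gromov,
\emph{Asymptotic invariants of infinite groups}, Geometric group theory, Vol.~2,
London Math. Soc. Lecture Note Ser. \textbf{182}, Cambridge Univ. Press, 1993.

\bibitem{KRZ} P. Koskela, T. Rajala and Y. R.-Y. Zhang,
\emph{A density problem for Sobolev spaces on Gromov hyperbolic domains},
Nonlinear Anal. \textbf{154} (2017), 189--209.

\bibitem{KZ} P. Koskela and Y. R.-Y. Zhang,
\emph{A density problem for Sobolev spaces on planar domains},
Arch. Ration. Mech. Anal. \textbf{222} (2016), 1--14.

\bibitem{KSS} T. Kumagai, N. Shanmugalingam and R. Shimizu,
\emph{Finite dimensionality of Besov spaces and potential-theoretic decomposition
of metric spaces}, arXiv:2409.01292.

\bibitem{La} T. J. Laakso,
\emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e
inequality}, Geom. Funct. Anal. \textbf{10} (2000), 111--123.

\bibitem{Le} H. Lebesgue,
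\emph{Sur le probl\`eme de Dirichlet},
Rend. Circ. Mat. Palermo \textbf{24} (1907), 371--402.

\bibitem{Li} J. Lindquist,
\emph{Weak capacity and modulus comparability in Ahlfors regular metric spaces},
Anal. Geom. Metr. Spaces \textbf{4} (2016), 399--424.

\bibitem{M} G. D. Mostow,
\emph{Quasi-conformal mappings in $n$-space and the rigidity of hyperbolic space
forms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{34} (1968), 53--104.

\bibitem{P} P. Pansu,
\emph{Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e
$1$}, Rend. Sem. Mat. Univ. Politec. Torino, special issue (1989), 95--120.

\end{thebibliography}

\end{document}
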